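\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.3in,vmargin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\FS}{\mathfrak S}
\newcommand{\CH}{\mathcal H}
\newcommand{\CF}{\mathcal F}
\newcommand{\CU}{\mathcal U}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\ls}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The NLS system on the line]{Optimal Sobolev and Schatten exponents for the cubic NLS system on the line}
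\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the cubic nonlinear Schr\"odinger system with infinitely many components on the real line. For every $1\le\alpha<\infty$, we prove that it is globally well-posed in the Sobolev--Schatten class of regularity $s$ and exponent $\alpha$ if and only if $s>-1/(2\alpha)$. This holds for data of any size and for both signs of the nonlinearity. In particular, the system is globally well-posed in every Schatten class with finite exponent, although orthonormal Strichartz estimates require $\alpha<2$. For $\alpha>2$ the density can diverge, and we show that it converges after renormalisation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The NLS system on the line}
We study the cubic NLS system
\begin{equation}\label{eq:system}
i\partial_tu_n=-\partial_x^2u_n\pm\rho u_n,\qquad \rho=\sum_m\lambda_m|u_m|^2,\qquad x\in\R,
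\end{equation}
where the weights $\lambda_m$ are real. The density operator $\ga=\sum_m\lambda_m\pr{u_m}$ then satisfies
\begin{equation}\label{eq:NLSS}\tag{NLSS}
i\partial_t\ga=[-\partial_x^2\pm\rho_\ga,\ga],\qquad \rho_\ga(x)=\ga(x,x),\qquad \ga(0)=\ga_0.
\end{equation}
This is also known as the Hartree equation with contact interaction, or the Alber equation. The data are measured by two parameters: the Sobolev regularity $s$ of the components and the summability exponent $\alpha$ of the weights.

Hadama and Rout \cite{HR} ask for the optimal choices of $s$ and $\alpha$. They study the case $s=0$ on the circle, where subtracting an infinite constant from the density gives well-posedness up to $\alpha=2$. In this paper we answer the question on the line, for all $s\in\R$ and all finite $\alpha\ge1$, including the endpoints.

\subsection{Notation}
We write $a\ls b$ for $a\le Cb$, and $a\sim b$ if also $b\ls a$. A norm without a subscript is the norm of $L^2(\R)$ or the operator norm on that space. The inner product is linear in its first argument. We set $P:=-i\partial_x$ and $\jp{a}:=(1+a^2)^{1/2}$.

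\subsubsection*{Sobolev--Schatten classes}
Let $\FS^\alpha$ be the Schatten class on $L^2(\R)$. For $s\in\R$ and $1\le\alpha<\infty$, define
\[
\CH^{s,\alpha}:=\{\ga=\jp P^{-s}B\jp P^{-s}: B=B^*\in\FS^\alpha\},\qquad \|\ga\|_{\CH^{s,\alpha}}:=\|B\|_{\FS^\alpha}.
\]
Its elements are operators from $H^{-s}$ to $H^s$. If $(u_m)$ is orthonormal in $H^s$, the norm of $\sum\lambda_m\pr{u_m}$ is $\|\lambda\|_{\ell^\alpha}$.

\subsubsection*{Smooth solutions}
Let $\CF$ be the real span of the operators $\pr u$ with $u$ a Schwartz function. It is dense in every $\CH^{s,\alpha}$. For $\ga_0\in\CF$, the system \eqref{eq:system} has finitely many components and conserves the mass of each. The standard $L^2$ theory \cite{Tsu}, with persistence of regularity and decay, gives a unique global Schwartz solution. We call the resulting $\ga(t)=:S(t)\ga_0\in\CF$ a \emph{smooth solution}.

\subsection{Previous results}
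The equation with infinitely many particles has been studied in \cite{LS,CHP,FS}, among other works; see \cite{HR,Ath} for the circle. The main tool at low regularity is the orthonormal Strichartz estimate of Frank, Lewin, Lieb and Seiringer \cite{FLLS} and Frank and Sabin \cite{FS}. On the line it reads
\begin{equation}\label{eq:OS}
\|\rho_{e^{-itP^2}\ga_0e^{itP^2}}\|_{L^p_tL^q_x}\ls\|\ga_0\|_{\FS^\alpha},\qquad \frac2p+\frac1q=1,\quad 1\le q<\infty,
\end{equation}
and it holds exactly when $\alpha\le 2q/(q+1)$. Thus it always requires $\alpha<2$.

For a single equation, Killip, Vi\c san and Zhang \cite{KVZ} and Koch and Tataru \cite{KT} proved a priori bounds in $H^s(\R)$ for $s>-1/2$. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved well-posedness in this range, using commuting flows and local smoothing. Norm inflation occurs for $s\le-1/2$ \cite{CCT,Kis,Oh}. We know of no earlier well-posedness result for \eqref{eq:NLSS} on the line in $\CH^{s,\alpha}$ with $s<0$, or with $s=0$ and $\alpha>2$.

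\subsection{Optimal well-posedness}
We use the same notion of well-posedness as \cite{HKV}.

\begin{theorem}[Optimal well-posedness for the cubic NLS system]\label{thm:main}
Let $1\le\alpha<\infty$ and $s\in\R$, and take either sign in \eqref{eq:NLSS}.
\begin{itemize}
\item[$(i)$] (Well-posedness.) If $s>-\frac1{2\alpha}$, the map $(t,\ga_0)\mapsto S(t)\ga_0$ extends uniquely from $\R\times\CF$ to a continuous map $\R\times\CH^{s,\alpha}\to\CH^{s,\alpha}$. The extension is a one-parameter group, and
\[
\sup_{t\in\R}\|S(t)\ga_0\|_{\CH^{s,\alpha}}\le C(R)\qquad\text{if }\|\ga_0\|_{\CH^{s,\alpha}}\le R.
\]
Moreover, $S(t)\ga_0=U\ga_0U^*$ for a unitary operator $U=U(t;\ga_0)$ such that $U$ and $U^*$ are bounded on $H^s$.
\item[$(ii)$] (Ill-posedness.) If $s\le-\frac1{2\alpha}$, there is no $t_*>0$ for which this map extends to a continuous map $[0,t_*]\times\CH^{s,\alpha}\to\CH^{s,\alpha}$.
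\end{itemize}
\end{theorem}

\begin{remark}
At $s=0$, every finite Schatten exponent is allowed. In the Hilbert--Schmidt scale, the threshold is $s=-1/4$. The scaling-critical regularity is $-1/2$ for every $\alpha$, so scaling predicts the threshold only when $\alpha=1$. For $\alpha>1$, the obstruction is a dilute cloud of fast particles, which changes the phase of a slow particle by a non-constant amount in an arbitrarily short time.
\end{remark}

Renormalisation is needed to make sense of the potential. Since the line has infinite volume, we replace the mean used in \cite{HR} by a local average. Fix a real $\omega\in C_c^\infty(\R)$ with $\int\omega=1$, and set
\[
\overline\rho_\ga(t,x):=\rho_\ga(t,x)-\int_\R\rho_\ga(t,y)\omega(y)\,dy.
\]
Replacing $\rho_\ga$ by $\overline\rho_\ga$ does not change \eqref{eq:NLSS} for smooth solutions.

\begin{theorem}[Existence of the renormalised density]\label{thm:density}
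For every $1\le\alpha<\infty$, the map $\ga_0\mapsto\overline\rho_{S(\cdot)\ga_0}$ extends from $\CF$ to a continuous map $\CH^{0,\alpha}\to\mathcal D'(\R^2)$. If $\alpha>2$, the map $\ga_0\mapsto\rho_{S(\cdot)\ga_0}$ has no such extension.
\end{theorem}

\begin{remark}
For rank-one data, Theorem \ref{thm:main} gives another proof of the NLS result of \cite{HKV}, modulo a spatially constant phase. For $s<0$, our solutions are defined as limits of smooth solutions, and we make no claim about their density. We also make no claim on the circle, where the Lax operator used below has a pole at periodic boundary conditions.
\end{remark}

\subsection{Method of proof}
We use the Lax operator $L=P+K$, where $K$ has kernel $\frac i2\one_{x>y}\ga(x,y)$. This realises the formal operator $\partial+\sum_jq_j\partial^{-1}r_j$, which is classical in the theory of the vector NLS and KP hierarchies; see \cite{Zak,Kri,Mil}. A single unitary propagator $U(t)$ conjugates both $\ga$ and $L$.

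Macaev's theorem on triangular truncation, together with an averaging estimate, shows that $K$ is of lower order than $P$ when $s>-1/(2\alpha)$. Sobolev weights can then be replaced by powers of $\re L$, which gives a priori bounds and compactness of the propagators. Norm equivalences of this type are familiar from the Benjamin--Ono equation \cite{GKT,KLV}.

The main difficulty is uniqueness of the limit. Given two limiting propagators $U$ and $U'$, we show that $U'U^*$ cannot move mass in space. We conjugate by $e^{\ka x}$, as in the Combes--Thomas argument \cite{CT}. The growth of $U$ in this weight is cancelled by a function of $L$ that is the same for both limits. The remaining growth is $e^{o(\ka)}$, which we prove using a modified energy based on Kato smoothing \cite{Kat}. Letting $\ka\to\infty$ shows that $U'U^*$ is a multiplication operator, and the Lax relation forces it to be constant. This was motivated by the uniqueness of the QR factorisation in Symes' solution of the Toda lattice \cite{Sym}.

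\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the operator theory we need. Section \ref{sec:Lax} contains the estimates for $K$ and the a priori bounds. The weighted estimate is proved in Section \ref{sec:weight}. Sections \ref{sec:WP} and \ref{sec:density} prove Theorems \ref{thm:main} and \ref{thm:density}, respectively.

The substitution $\ga\mapsto-\ga$ exchanges the two signs in \eqref{eq:NLSS}. We therefore take the sign $+$ from now on.

\section{Preliminary results}\label{sec:prelim}

We use the following theorem of Macaev; see \cite[Chapter III]{GK}.

\begin{lemma}[Triangular truncation]\label{lem:Macaev}
Let $1<\beta<\infty$. The map that multiplies an integral kernel by $\one_{x>y}$ is bounded on $\FS^\beta(L^2(\R))$.
\end{lemma}

Fix $0<\nu<1/2$, and write
\[
\|B\|_{(\nu)}:=\|\jp P^{-\nu}B\jp P^{-\nu}\|.
\]
In this section $B$ and $B'$ are bounded on $L^2$, so $P+B$ has domain $H^1$. The constants depend on these operators only through $\|\cdot\|_{(\nu)}$.

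\begin{lemma}\label{lem:res}
Let $\lambda\notin\R$, and suppose that $\|B\|_{(\nu)}\|\jp P^{2\nu}(P-\lambda)^{-1}\|\le1/2$. Then $P+B-\lambda$ is invertible and
\begin{equation}\label{eq:res}
\|(P+B-\lambda)^{-1}f\|_{H^\nu}\le2\|(P-\lambda)^{-1}f\|_{H^\nu}.
\end{equation}
If $B'$ satisfies the same hypothesis, then
\begin{equation}\label{eq:resdiff}
|\jp{((P+B-\lambda)^{-1}-(P+B'-\lambda)^{-1})f,g}|
\le4\|B-B'\|_{(\nu)}\|(P-\lambda)^{-1}f\|_{H^\nu}\|(P-\lambda)^{-1}g\|_{H^\nu}.
\end{equation}
\end{lemma}

\begin{proof}
The operator $(P-\lambda)^{-1}B$ has norm at most $1/2$ on $H^\nu$. A Neumann series gives invertibility and \eqref{eq:res}. For \eqref{eq:resdiff}, use the resolvent identity and apply \eqref{eq:res} to one resolvent and to the adjoint of the other.
\end{proof}

Next we define a functional calculus. Fix an integer $m\ge2$, and put
\[
\varphi(\lambda):=\exp(-\lambda^{2m}),\qquad \Sigma_M:=\Big\{\lambda\in\mathbb C:|\im\lambda|<M+\tan\Big(\frac\pi{8m}\Big)|\re\lambda|\Big\}.
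\]
For $M\ge1$, $\lambda\notin\Sigma_M$ and $\xi\in\R$, we have $|\xi-\lambda|\gtrsim\jp\xi+|\lambda|$. Hence, if $\|B\|_{(\nu)},\|B'\|_{(\nu)}\le R$ and $M\ge M(R)$, Lemma \ref{lem:res} gives, outside $\Sigma_M$,
\begin{equation}\label{eq:sector}
\begin{gathered}
\|(P+B-\lambda)^{-1}-(P+B'-\lambda)^{-1}\|\ls|\lambda|^{2\nu-2}\|B-B'\|_{(\nu)},\\
\|(P+B-\lambda)^{-1}\|\ls|\lambda|^{-1}.
\end{gathered}
\end{equation}
If $\Psi$ is entire and rapidly decreasing in every $\Sigma_M$, we set
\[
\Psi(P+B):=\frac1{2\pi i}\int_{\partial\Sigma_M}\Psi(\lambda)(\lambda-P-B)^{-1}\,d\lambda.
\]
As usual, this is independent of $M\ge M(R)$ and multiplicative in $\Psi$. It satisfies $(P+B)\Psi(P+B)=(\lambda\Psi)(P+B)$, and $\Psi(P+B)^*=\Psi(P+B^*)$ if $\Psi$ is real on $\R$. It applies to $e^{a\lambda}\varphi((\lambda+b)/\ka)$ for all $a,b\in\mathbb C$ and $\ka>0$. By \eqref{eq:sector},
\begin{align}
\|\Psi(P+B)-\Psi(P+B')\|&\ls_{\Psi,R}\|B-B'\|_{(\nu)},\label{eq:calc1}\\
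\|\varphi((P+B)/\ka)-\varphi(P/\ka)\|&\ls_R\ka^{2\nu-1}\qquad(\ka\ge M(R)).\label{eq:calc2}
\end{align}
For the second bound, take $M=\ka$.

\begin{lemma}[Equivalence of Sobolev norms]\label{lem:equiv}
There is $c=c(\nu)>0$ with the following property. If $B=B^*$, $\|B\|_{(\nu)}\le c$ and $A=P+B$, then
\[
\|\jp A^rf\|\sim\|f\|_{H^r}\qquad\text{for }|r|\le1-\nu.
\]
\end{lemma}

\begin{proof}
Put $y=\sqrt{1+\tau}$. For real $a$,
\[
\jp a^{2\nu}=c_\nu\int_0^\infty\tau^{\nu-1}\Big(1-\frac\tau y\im\frac1{a-iy}\Big)\,d\tau.
\]
For $f\in H^1$, the spectral theorem and \eqref{eq:resdiff} give
\begin{align*}
\big|\|\jp A^\nu f\|^2-\|f\|_{H^\nu}^2\big|
&\ls c\int_\R|\widehat f(\xi)|^2\jp\xi^{2\nu}\int_0^\infty\frac{\tau^{\nu-1/2}}{\tau+\jp\xi^2}\,d\tau\,d\xi\\
&\ls c\int_\R|\widehat f(\xi)|^2\jp\xi^{4\nu-1}\,d\xi\ls c\|f\|_{H^\nu}^2.
\end{align*}
Since $H^1$ is a core for both operators, this proves the case $r=\nu$ when $c$ is small. Duality gives $r=-\nu$. It follows that
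\[
\|\jp A^{1-\nu}f\|=\|\jp A^{-\nu}(A-i)f\|\sim\|(P-i)f+Bf\|_{H^{-\nu}}\sim\|f\|_{H^{1-\nu}},
\]
because $\|Bf\|_{H^{-\nu}}\le c\|f\|_{H^{1-\nu}}$. Interpolation and duality give the remaining exponents.
\end{proof}

\section{The Lax operator and a priori estimates}\label{sec:Lax}

Until the end of Section \ref{sec:wellposed}, we fix $1\le\alpha<\infty$ and $s>-1/(2\alpha)$. Set $\sigma:=\max(-s,0)$, and choose $\beta\in(1,\infty)$ with $\beta\ge\alpha$ and $\sigma<1/(2\beta)$. We write
\[
\nu:=\frac1{2\beta},\qquad\delta:=\nu-\sigma>0,\qquad\|\ga\|_*:=\|\ga\|_{\CH^{-\sigma,\beta}}\le\|\ga\|_{\CH^{s,\alpha}}.
\]
We also fix the integer $m$ in the definition of $\varphi$ so that $m>5/(\nu\delta)$.

\subsection{The Lax equation}
For $\ga\in\CF$ and $\im z\le0$, let $K_z=K_z(\ga)$ be the operator with kernel
\[
K_z(x,y):=\tfrac i2e^{-iz(x-y)}\one_{x>y}\,\ga(x,y).
\]
It is norm continuous in $z$, and holomorphic for $\im z<0$. It is bounded on every $H^k$, because $[P,K_z(\ga)]=K_z([P,\ga])$. For real $\mu$ we have $e^{-i\mu x}K_ze^{i\mu x}=K_{z+\mu}$. We set
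\[
K:=K_0,\qquad L_z:=P+K_z,\qquad L:=P+K,\qquad T:=\tfrac12(K+K^*),\qquad A:=P+T.
\]

For a smooth solution with density $\rho$, let $U(t,t')$ be the unitary propagator of $P^2+\rho(t)$, and let $U(t):=U(t,0)$. Thus $\ga(t)=U(t)\ga_0U(t)^*$.

\begin{lemma}\label{lem:Lax}
Every smooth solution satisfies
\begin{equation}\label{eq:Lax}
i\partial_tL_z=[P^2+2zP+\rho,L_z]=[P^2+\rho-2zK_z,L_z].
\end{equation}
In particular, $L(t)=U(t)L(0)U(t)^*$ and $A(t)=U(t)A(0)U(t)^*$.
\end{lemma}

\begin{proof}
On kernels, $[P^2+2zP,\cdot\,]$ acts as $-(\partial_x-\partial_y+2iz)(\partial_x+\partial_y)$. When this is applied to $K_z$, the term $2iz$ cancels the derivative of the exponential. The derivative of $\one_{x>y}$ contributes multiplication by $-i\partial_x\rho$. Therefore
\[
[P^2+2zP+\rho,K_z]=K_z([P^2+\rho,\ga])-i\partial_x\rho=i\partial_tK_z-i\partial_x\rho.
\]
Adding $[\rho,P]=i\partial_x\rho$ gives the first identity. The two generators in \eqref{eq:Lax} differ by $2zL_z$, which gives the second. Taking $z=0$ gives the conjugation formula for $L$, and taking its real part gives the one for $A$.
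\end{proof}

\subsection{Estimates for the truncated kernel}

\begin{lemma}\label{lem:K}
For $\ga\in\CF$, we have
\begin{align}
\|K_z\|_{(\nu)}&\ls(|z|/\ka)^{2\sigma}\ka^{-\delta}\|\ga\|_*&&\text{if }\ka:=-\im z\ge1,\label{eq:K1}\\
\|K\|_{(\nu)}&\ls\|\ga\|_*,\label{eq:K2}\\
\|T\|_{H^r\to H^r}&\ls_r\|\ga\|_{\CH^{r,\beta}}&&\text{if }r\ge0.\label{eq:K3}
\end{align}
\end{lemma}

\begin{proof}
Write $\ga=\jp P^\sigma B\jp P^\sigma$, and normalise $\|B\|_{\FS^\beta}=\|\ga\|_*=1$. For Schwartz $f,g$ and $\im z<0$, Fourier inversion in $x-y$ gives
\begin{equation}\label{eq:Cauchy}
\jp{K_zf,g}=-\frac1{4\pi}\int_\R\frac{\Phi(\eta)}{\eta-z}\,d\eta,\qquad\Phi(\eta):=\jp{\ga e^{i\eta x}f,e^{i\eta x}g}.
\end{equation}
By Cauchy--Schwarz, $|\jp{K_zf,g}|\le q(f)q(g)$, where $q$ is the seminorm
\[
q(f)^2:=\int_\R\big\||B|^{1/2}\jp P^\sigma e^{i\eta x}f\big\|^2\frac{d\eta}{|\eta-z|}.
\]

Suppose that $\|f\|=1$ and that $\widehat f$ is supported in $[-N,N]$, where $N\ge1$. Put $v_\eta:=\jp P^\sigma e^{i\eta x}f$. For $\ell\ge\ka$, consider the positive operator
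\[
G_\ell:=\frac1\ell\int_{|\eta-\re z|\le\ell}\pr{v_\eta}\,d\eta.
\]
On the range of integration, $\|v_\eta\|^2\ls b:=(|z|/\ka)^{2\sigma}(N+\ell)^{2\sigma}$. Hence $\Tr G_\ell\ls b$. The Fourier support of $v_\eta$ also gives
\[
\jp{G_\ell h,h}\ls\frac b\ell\int_\R\|\one_{|P-\eta|\le N}h\|^2\,d\eta=\frac{2bN}\ell\|h\|^2.
\]
Thus $\|G_\ell\|\ls b\min(1,N/\ell)$. By H\"older's inequality in Schatten classes,
\[
\Tr(|B|G_\ell)\le(\Tr G_\ell)^{1-1/\beta}\|G_\ell\|^{1/\beta}\ls b\min(1,N/\ell)^{2\nu}\ls(|z|/\ka)^{2\sigma}N^{\sigma+\nu}\ell^{-\delta}.
\]
Summing over $\ell=2^j\ka$, $j\ge0$, yields $q(f)^2\ls(|z|/\ka)^{2\sigma}N^{\sigma+\nu}\ka^{-\delta}$. Since $\sigma+\nu<2\nu$, a dyadic decomposition of a general $f$ proves \eqref{eq:K1}.

For \eqref{eq:K2}, it remains to estimate $K-K_{-i}$. We compare
\[
\Phi(\eta)=\jp{Be^{i\eta x}\jp{P+\eta}^\sigma f,e^{i\eta x}\jp{P+\eta}^\sigma g}
\quad\text{with}\quad
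\Phi_0(\eta):=\jp{Be^{i\eta x}\jp P^\sigma f,e^{i\eta x}\jp P^\sigma g}.
\]
Since $|\jp{\xi+\eta}^\sigma-\jp\xi^\sigma|\ls\min(|\eta|,|\eta|^\sigma)$, we have
\[
|\Phi(\eta)-\Phi_0(\eta)|\ls\min(|\eta|,|\eta|^{2\sigma})\|f\|_{H^\sigma}\|g\|_{H^\sigma}.
\]
Apply \eqref{eq:Cauchy} to $K_{-i\epsilon}-K_{-i}$ with $0<\epsilon<1$. The resulting kernel is bounded by $(|\eta|\jp\eta)^{-1}$. As $2\sigma<1$, the contribution of $\Phi-\Phi_0$ is $O(\|f\|_{H^\sigma}\|g\|_{H^\sigma})$, uniformly in $\epsilon$. As $\epsilon\to0$, the contribution of $\Phi_0$ tends to
\[
\jp{(K(B)-K_{-i}(B))\jp P^\sigma f,\jp P^\sigma g}.
\]
Lemma \ref{lem:Macaev} gives $\|K(B)\|\ls1$. The same bound holds for $K_{-i}(B)$ by the Poisson formula
\begin{equation}\label{eq:Poisson}
K_{-i\ka}=\frac1\pi\int_\R\frac\ka{\mu^2+\ka^2}\,e^{-i\mu x}Ke^{i\mu x}\,d\mu.
\end{equation}
This proves \eqref{eq:K2}.

Finally, $T=K-\frac i4\ga$. For integer $r$, \eqref{eq:K3} follows from Lemma \ref{lem:Macaev} and repeated use of $[P,K(\ga)]=K([P,\ga])$. This argument bounds $K(\ga)-\frac i4\ga$ without assuming that $\ga$ is self-adjoint, so complex interpolation gives all $r\ge0$.
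\end{proof}

\subsection{A priori bounds}
Let $r_0:=1-\nu$ if $s<0$, and $r_0:=s+1$ if $s\ge0$. In both cases $r_0>\max(|s|,1/2)$.

\begin{proposition}\label{prop:apriori}
Every smooth solution with $\|\ga_0\|_{\CH^{s,\alpha}}\le R$ satisfies
\[
\|\ga(t)\|_{\CH^{s,\alpha}}+\|U(t,t')\|_{H^r\to H^r}\le C(R)\qquad\text{for all }t,t'\in\R,\ |r|\le r_0.
\]
\end{proposition}

\begin{proof}
Since $\ga(t)=U(t)\ga_0U(t)^*$, it suffices to bound the propagator.

\smallskip\noindent\textbf{The case $s<0$.}
For $M\ge1$, the kernel $M^{-2}\ga(M^{-2}t;x/M,y/M)$ is again a smooth solution. Its initial $\|\cdot\|_*$ norm is at most $M^{2\sigma-1}R$. At the cost of constants depending on $R$, we may therefore assume that $\|\ga_0\|_*$ is small.

As long as $\|\ga(t)\|_*$ is below a fixed small constant, \eqref{eq:K2} and Lemma \ref{lem:equiv} give
\[
\|\ga(t)\|_*\sim\|\jp{A(t)}^{-\sigma}\ga(t)\jp{A(t)}^{-\sigma}\|_{\FS^\beta}.
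\]
The right-hand side is conserved by Lemma \ref{lem:Lax}. A continuity argument gives $\|\ga(t)\|_*\ls\|\ga_0\|_*$ for all $t$. Consequently, for $|r|\le1-\nu$,
\[
\|U(t,t')f\|_{H^r}\sim\|\jp{A(t)}^rU(t,t')f\|=\|\jp{A(t')}^rf\|\sim\|f\|_{H^r}.
\]

\noindent\textbf{The case $s\ge0$.}
Suppose that the bound on $U$ holds for some $r\in[0,s]$, as it does for $r=0$. Then $\ga(t)$ is uniformly bounded in $\CH^{r,\beta}$, so $T(t)$ is uniformly bounded on $H^r$ by \eqref{eq:K3}. The identity
\begin{equation}\label{eq:PU}
PU(t,t')=U(t,t')(P+T(t'))-T(t)U(t,t')
\end{equation}
gives the bound on $H^{r+1}$. By interpolation, finitely many steps reach $r=s$ and then $r=s+1$. Negative exponents follow by duality.
\end{proof}

\section{Exponentially weighted estimates for the propagator}\label{sec:weight}

Define
\[
\Psi_{\ka,t}(\lambda):=e^{2\ka t\lambda}\varphi(\lambda/\ka).
\]
The essential feature of the next estimate is that its exponent is $o(\ka)$.

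\begin{proposition}\label{prop:weight}
Given $R,t_*>0$, there are $C$ and $\ka_0$ with the following property. Let $\ga$ be a smooth solution with $\sup_t\|\ga(t)\|_*\le R$. For $|t|\le t_*$, $\ka\ge\ka_0$ and $h\in C_c^\infty(\R)$,
\begin{align}
\|e^{-\ka x}\Psi_{\ka,-t}(L(0))U(t)^*h\|&\le\exp(C\ka^{1-\delta/2})\|e^{-\ka x}h\|,\label{eq:W1}\\
\|e^{\ka x}\Psi_{\ka,t}(L(0))^*U(t)^*h\|&\le\exp(C\ka^{1-\delta/2})\|e^{\ka x}h\|.\label{eq:W2}
\end{align}
\end{proposition}

\begin{proof}
Let $\mathcal Rf(x)=f(-x)$. Then $\mathcal R\ga\mathcal R$ is a smooth solution, with propagator $\mathcal RU\mathcal R$ and Lax operator $-\mathcal RL^*\mathcal R$. Since $\varphi$ is even, \eqref{eq:W2} follows from \eqref{eq:W1}. We prove \eqref{eq:W1}. Below, $\tau$ lies between $0$ and $t$, constants may depend on $R$ and $t_*$, and $\ka$ is large.

\smallskip\noindent\textbf{Step 1: Removing the weight.}
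For $\im z\le0$, let $\CU_z(\tau,t)$ be the propagator of
\begin{equation}\label{eq:aux}
i\partial_\tau f=(P^2+\rho-2zK_z)f.
\end{equation}
Its Dyson series shows that it is bounded on every $H^k$, continuous in $z$, and holomorphic for $\im z<0$. We claim that
\begin{equation}\label{eq:conj}
e^{-izx}U(\tau,t)\big[e^{2iz(\tau-t)\lambda}\varphi(\lambda/\ka)\big]_{\lambda=L(t)}h
=e^{iz^2(\tau-t)}\CU_z(\tau,t)\,\varphi\Big(\frac{L_z(t)+z}\ka\Big)e^{-izx}h.
\end{equation}
For real $z$ we have $e^{-izx}Le^{izx}=L_z+z$, so the two sides agree at $\tau=t$. By Lemma \ref{lem:Lax}, the left-hand side evolves with generator
\[
(P+z)^2+\rho-2z(L_z+z)=P^2+\rho-2zK_z-z^2,
\]
and so does the right-hand side. This proves \eqref{eq:conj} for real $z$. When paired with a compactly supported test function, both sides are holomorphic in $\im z<0$ and continuous up to $\R$. Hence \eqref{eq:conj} holds for all $\im z\le0$.

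From now on $z=-i\ka$, and we set
\[
\Lambda(\tau):=\ka^{-1}(L_z(\tau)-i\ka).
\]
Note that $z^2$ is real. Taking $\tau=0$ in \eqref{eq:conj} and using Lemma \ref{lem:Lax}, we see that \eqref{eq:W1} follows from
\begin{equation}\label{eq:goal}
\|\CU_z(\tau,t)\varphi(\Lambda(t))\|\le\exp(C\ka^{1-\delta/2}).
\end{equation}

We will use two properties of solutions $f$ of \eqref{eq:aux} with values in $\bigcap_kH^k$. First, by \eqref{eq:Lax}, applying $\Lambda$ or a resolvent of $L_z$ to $f$ gives another solution. Second,
\begin{equation}\label{eq:mass}
\big|\partial_\tau\|f\|^2\big|\le4\ka|\jp{K_zf,f}|.
\end{equation}

\smallskip\noindent\textbf{Step 2: A modified energy.}
Let $N:=\ka^{1+\delta/2}$. Since $2\sigma<1$, \eqref{eq:K1} gives, for real $|\mu|\le N$,
\begin{equation}\label{eq:small}
\|\jp{P-\mu}^{-\nu}K_z\jp{P-\mu}^{-\nu}\|=\|K_{z+\mu}\|_{(\nu)}\le\epsilon:=C\ka^{-\delta/2}.
\end{equation}
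Define
\[
f_\mu:=(L_z-\mu-i)^{-1}f,\qquad E[f]:=\int_{-N}^N\|f_\mu\|^2\,d\mu.
\]
We apply Lemma \ref{lem:res} with $\lambda=i$, after conjugating by $e^{i\mu x}$. This gives
\begin{equation}\label{eq:fmu}
\begin{gathered}
\|\jp{P-\mu}^\nu f_\mu\|\le2\|\jp{P-\mu}^{\nu-1}f\|,\\
\|f_\mu-(P-\mu-i)^{-1}f\|\ls\epsilon\|\jp{P-\mu}^{\nu-1}f\|.
\end{gathered}
\end{equation}
Because $\nu<1/2$, Plancherel's theorem yields
\[
\int_\R\|\jp{P-\mu}^{\nu-1}f\|^2\,d\mu\ls\|f\|^2,\qquad
\int_{-N}^N\|(P-\mu-i)^{-1}f\|^2\,d\mu\gtrsim\|\one_{|P|\le N}f\|^2.
\]
Each $f_\mu$ solves \eqref{eq:aux}. Thus \eqref{eq:mass}, \eqref{eq:small} and the first bound in \eqref{eq:fmu} give
\begin{equation}\label{eq:E}
E[f]\ls\|f\|^2,\qquad|\partial_\tau E[f]|\ls\ka\epsilon\|f\|^2.
\end{equation}
The second bound in \eqref{eq:fmu} gives $\|\one_{|P|\le N}f\|^2\ls E[f]+\epsilon^2\|f\|^2$.

To control the high frequencies, apply \eqref{eq:res} with $\lambda=i\ka$ to obtain
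\begin{equation}\label{eq:Hnu}
\|f\|_{H^\nu}\le2\ka^\nu\|\Lambda f\|.
\end{equation}
It follows that $\|\one_{|P|>N}f\|^2\le4\ka^{-\nu\delta}\|\Lambda f\|^2$. After absorbing $\epsilon^2\|f\|^2$, we obtain
\begin{equation}\label{eq:coercive}
\|f\|^2\le CE[f]+\tfrac12\eta\|\Lambda f\|^2,\qquad\eta:=C\ka^{-\nu\delta}.
\end{equation}

\smallskip\noindent\textbf{Step 3: A crude bound for all moments.}
Let $f(\tau):=\CU_z(\tau,t)\varphi(\Lambda(t))g$ with $\|g\|=1$, and put
\[
y_j(\tau):=\|\Lambda(\tau)^jf(\tau)\|^2.
\]
Using the contour $\partial\Sigma_\ka$ and \eqref{eq:sector}, we find
\begin{equation}\label{eq:initial}
y_j(t)\ls\Big(\int_{\partial\Sigma_1}|\zeta-i|^j|\varphi(\zeta-i)|\,|d\zeta|\Big)^2\le C^{j+1}(j!)^{1/m}.
\end{equation}
Here we used that $|\varphi(\zeta-i)|\ls\exp(-c|\zeta|^{2m})$ on $\partial\Sigma_1$.

Since $\Lambda^jf$ solves \eqref{eq:aux}, the estimates \eqref{eq:mass}, \eqref{eq:small} and \eqref{eq:Hnu} imply
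\[
|y_j'|\le16\epsilon\ka^{1+2\nu}y_{j+1}\le\ka^2y_{j+1}.
\]
We iterate the integral form of this inequality. The remainder after $n$ steps is at most $(\ka^2t_*)^n(n!)^{-1}\sup_\tau y_{j+n}(\tau)$. It tends to zero by \eqref{eq:initial}, because $y_{j+n}(\tau)\le\|\CU_z(\tau,t)\|^2y_{j+n}(t)$. Only the finiteness of $\sup_\tau\|\CU_z(\tau,t)\|$ is used here. Since $(j+k)!\le2^{j+k}j!\,k!$ and $m\ge2$, we obtain
\begin{equation}\label{eq:crude}
\begin{split}
y_j(\tau)\le\sum_{k\ge0}\frac{(\ka^2t_*)^k}{k!}y_{j+k}(t)
&\le C^{j+1}(j!)^{1/m}\sum_{k\ge0}\frac{(C\ka^2)^k}{\sqrt{k!}}\\
&\le C^{j+1}(j!)^{1/m}e^{C\ka^4}.
\end{split}
\end{equation}

\smallskip\noindent\textbf{Step 4: Closing the estimate.}
Let $J:=\lceil\ka^5\rceil$, and set
\[
Y:=\sum_{j=0}^{J-1}\eta^jy_j,\qquad\mathcal E:=\sum_{j=0}^{J-1}\eta^jE[\Lambda^jf].
\]
Since $m>5/(\nu\delta)$, we have $\eta J^{1/m}\to0$ as $\ka\to\infty$. For large $\ka$, \eqref{eq:initial} and \eqref{eq:crude} therefore give
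\[
Y(t)\ls1,\qquad\eta^Jy_J(\tau)\ls2^{-J}e^{C\ka^4}\le1.
\]
Apply \eqref{eq:coercive} to $\Lambda^jf$, multiply by $\eta^j$, and sum over $j<J$. This yields
\[
Y\le C\mathcal E+\tfrac12Y+\tfrac12\eta^Jy_J,
\]
so $Y\ls\mathcal E+1$. By \eqref{eq:E}, we have $\mathcal E(t)\ls1$ and $|\mathcal E'|\ls\ka\epsilon(\mathcal E+1)$. Gr\"onwall's inequality now gives
\[
\|f(\tau)\|^2\le Y(\tau)\ls\exp(C\ka^{1-\delta/2}),
\]
which proves \eqref{eq:goal}.
\end{proof}

\section{Optimal well-posedness of the NLS system}\label{sec:WP}

\subsection{Proof of Theorem \ref{thm:main}$(i)$}\label{sec:wellposed}

\begin{definition}[Limit propagator]
Let $(t,\ga_0)\in\R\times\CH^{s,\alpha}$. An \emph{approximating sequence} is a sequence $(t_k,\ga_0^k)\in\R\times\CF$ converging to $(t,\ga_0)$. We write $\ga^k$ for the smooth solution with data $\ga_0^k$, and $U_k$ for its propagator from time $0$ to time $t_k$. A \emph{limit propagator} for $(t,\ga_0)$ is a strong $L^2$ limit of $U_k$ along an approximating sequence.
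\end{definition}

\begin{lemma}[Compactness]\label{lem:compact}
Every approximating sequence has a subsequence along which $U_k\to U$ and $U_k^*\to U^*$ strongly on $H^r$ for all $|r|<r_0$, with $U$ unitary. Along this subsequence,
\[
\ga^k(t_k)\to U\ga_0U^*\qquad\text{in }\CH^{s,\alpha}.
\]
\end{lemma}

\begin{proof}
Let $\psi$ solve $i\partial_\tau\psi=(P^2+\rho_{\ga^k})\psi$, with data $f\in C_c^\infty$ prescribed at time $0$ or at time $t_k$. By Proposition \ref{prop:apriori}, $\psi$ is bounded in $H^{1/2}$ uniformly in $k$ and $\tau$. Take a smooth $\zeta\ge0$ that vanishes for $|x|\le1$ and equals $1$ for $|x|\ge2$. For $n\ge1$,
\[
\Big|\partial_\tau\int\zeta(x/n)|\psi|^2\,dx\Big|\le\frac2n|\jp{P\psi,\zeta'(x/n)\psi}|\ls\frac1n\|\psi\|_{H^{1/2}}^2.
\]
Thus $(U_kf)$ and $(U_k^*f)$ are tight and bounded in $H^{1/2}$, hence precompact in $L^2$. A diagonal argument gives strong convergence of $U_k$ and $U_k^*$ along a subsequence. The limits are mutually adjoint isometries, so they are unitary. Convergence on $H^r$ follows from Proposition \ref{prop:apriori} by interpolation and density.

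In particular, $Y_k:=\jp P^sU_k\jp P^{-s}$ converges strongly to $Y:=\jp P^sU\jp P^{-s}$. If $B_k\to B$ in $\FS^\alpha$, then $Y_kB_kY_k^*\to YBY^*$ in $\FS^\alpha$, as one sees by approximating $B$ by operators of finite rank. Taking $B_k=\jp P^s\ga_0^k\jp P^s$ proves the last assertion.
\end{proof}

\begin{proposition}[Uniqueness up to a phase]\label{prop:unique}
If $U$ and $U'$ are limit propagators for the same $(t,\ga_0)$, then $U'=cU$ for a constant $c$ with $|c|=1$.
\end{proposition}

\begin{proof}
Let $W:=U'U^*$. Objects belonging to the second approximating sequence carry a prime. We may assume that Lemma \ref{lem:compact} applies to both sequences.

\smallskip\noindent\textbf{Step 1: $W$ is a multiplication operator.}
Let $L^k:=P+K(\ga_0^k)$, and fix a large $\ka$. By \eqref{eq:K2}, \eqref{eq:calc1} and the continuous dependence of the contour integral on $t$, the limits
\[
F_\pm:=\lim_{k\to\infty}\Psi_{\ka,\pm t_k}(L^k)
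\]
exist in operator norm. They do not depend on the approximating sequence. Moreover,
\[
G_\ka:=F_+F_-=\lim_{k\to\infty}\varphi(L^k/\ka)^2,
\]
and \eqref{eq:calc2} shows that $G_\ka\to1$ strongly as $\ka\to\infty$.

Take $f\in C_c^\infty((a+d,\infty))$ and $g\in C_c^\infty((-\infty,a))$, where $a\in\R$ and $d>0$. Apply \eqref{eq:W1} to the first sequence and \eqref{eq:W2} to the second. By Cauchy--Schwarz,
\begin{align*}
|\jp{G_\ka U^*f,U'^*g}|
&=\lim_{k\to\infty}\big|\jp{\Psi_{\ka,-t_k}(L^k)U_k^*f,\ \Psi_{\ka,t_k'}(L'^k)^*U_k'^*g}\big|\\
&\le\exp(2C\ka^{1-\delta/2})\|e^{-\ka x}f\|\|e^{\ka x}g\|\\
&\le\exp(2C\ka^{1-\delta/2}-\ka d)\|f\|\|g\|.
\end{align*}
Letting $\ka\to\infty$ gives $\jp{Wf,g}=0$. Thus $W$ preserves $L^2(a,\infty)$ for every $a$. Exchanging $U$ and $U'$ shows that $W^*$ does too. Therefore $W$ commutes with every $\one_{(a,\infty)}$, and so it is multiplication by a function $w$ with $|w|=1$.

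\smallskip\noindent\textbf{Step 2: $w$ is constant.}
By Lemma \ref{lem:K}, the maps $\ga\mapsto K_z(\ga)$, for real $z$ or $z=-i\ka$ with $\ka\ge1$, extend continuously from $\CH^{-\sigma,\beta}$ to bounded operators $H^\nu\to H^{-\nu}$. Formula \eqref{eq:Poisson} remains valid, since $\|K_\mu\|_{(\nu)}\ls\jp\mu^{2\nu}\|\ga\|_*$ and $2\nu<1$. Let $K_z$ and $K_z'$ now denote the operators associated with $U\ga_0U^*$ and $U'\ga_0U'^*$.

By Lemma \ref{lem:compact}, $U$ and $U'$ are isomorphisms of $H^{1/2}$, and we may pass to the limit in the Lax relation as an identity of forms on $H^{1/2}$. This gives
\[
U^*(P+K)U=P+K(\ga_0)=U'^*(P+K')U'.
\]
Hence $\jp{(P+K')wf,wg}=\jp{(P+K)f,g}$ for $f,g\in H^{1/2}$. Replacing $f,g$ by $e^{i\mu x}f,e^{i\mu x}g$, we obtain
\[
\jp{Pwf,wg}-\jp{Pf,g}=\jp{K_\mu f,g}-\jp{K_\mu'wf,wg}\qquad(\mu\in\R).
\]
The left-hand side is independent of $\mu$. By \eqref{eq:Poisson}, the identity therefore also holds with $\mu$ replaced by $-i\ka$. The right-hand side then tends to zero as $\ka\to\infty$, by \eqref{eq:K1}. Thus $P(wf)=wPf$ for every $f\in C_c^\infty$, which means that $\partial_xw=0$.
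\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}$(i)$]
Define $S(t)\ga_0:=U\ga_0U^*$, where $U$ is any limit propagator for $(t,\ga_0)$. By Lemma \ref{lem:compact} and Proposition \ref{prop:unique}, this is well defined and agrees with the smooth flow on $\CF$. Applying the same two results to subsequences shows that
\begin{equation}\label{eq:conv}
S(t_k)\ga_0^k\to S(t)\ga_0\qquad\text{in }\CH^{s,\alpha}
\end{equation}
for every approximating sequence.

Now let $(t_n,\ga_n)\to(t,\ga_0)$ in $\R\times\CH^{s,\alpha}$. By \eqref{eq:conv}, we can choose $\tilde\ga_n\in\CF$ such that
\[
\|\tilde\ga_n-\ga_n\|_{\CH^{s,\alpha}}+\|S(t_n)\tilde\ga_n-S(t_n)\ga_n\|_{\CH^{s,\alpha}}\le1/n.
\]
Applying \eqref{eq:conv} to $(t_n,\tilde\ga_n)$ proves joint continuity. Uniqueness of the extension and the group property follow by density. The bounds follow from Proposition \ref{prop:apriori}.
\end{proof}

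\subsection{Proof of Theorem \ref{thm:main}$(ii)$}
Let $\sigma:=-s\ge1/(2\alpha)$. Fix a real $\chi\in C_c^\infty((-1,1))$ with $\|\chi\|=1$.

\smallskip\noindent\textbf{The case $(s,\alpha)\ne(-1/2,1)$.}
Let $u(x)=e^{-x^2}$. For positive integers $J$ and $N$, set
\[
\ga_0^{J,N}:=\pr u+\frac1J\sum_{n\in I}\pr{\chi e^{inx}},\qquad I:=\mathbb Z\cap[N,2^JN).
\]
The map $f\mapsto(\jp n^\sigma\widehat{\chi f}(n))_{n\in\mathbb Z}$ is bounded from $H^\sigma(\R)$ to $\ell^2$. Factoring the sum through this map gives
\begin{equation}\label{eq:cloud}
\|\ga_0^{J,N}-\pr u\|_{\CH^{s,\alpha}}\ls\frac1J\Big(\sum_{n\in I}n^{-2\sigma\alpha}\Big)^{1/\alpha}\ls J^{\frac1\alpha-1}N^{\frac1\alpha-2\sigma}.
\end{equation}
In the present case, this tends to zero whenever $J,N\to\infty$.

We first fix $J$ and let $N\to\infty$. Write the components of the solution as $b(Nt,x)$ and $e^{inx-in^2t}a_n(Nt,x)$. With $\tau=Nt$ and $v_n=n/N$, the system becomes
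\begin{gather*}
(\partial_\tau+2v_n\partial_x-iN^{-1}\partial_x^2)a_n=-ira_n,\qquad(\partial_\tau-iN^{-1}\partial_x^2)b=-irb,\\
r=\frac1{JN}\sum_{n\in I}|a_n|^2+\frac{|b|^2}N.
\end{gather*}
Put $\tilde r(\tau,x):=(JN)^{-1}\sum_{n\in I}\chi^2(x-2v_n\tau)$, and define
\begin{align*}
\tilde a_n(\tau,x)&:=\chi(x-2v_n\tau)\exp\Big(-i\int_0^\tau\tilde r(\tau',x-2v_n(\tau-\tau'))\,d\tau'\Big),\\
\tilde b(\tau,x)&:=u(x)\exp\Big(-i\int_0^\tau\tilde r(\tau',x)\,d\tau'\Big).
\end{align*}
For $0\le\tau\le2$, these functions are bounded in $H^3$ uniformly in $n$ and $N$. They have the correct initial data and solve the system with errors $O_J(N^{-1})$ in $H^1$. In the norm $\|b\|_{H^1}+\max_n\|a_n\|_{H^1}$, the linear flow is isometric and the nonlinearity is Lipschitz on bounded sets, uniformly in $N$. A continuity argument and Gr\"onwall's inequality give, for large $N$,
\[
\|b(2)-\tilde b(2)\|_{H^1}+\max_n\|a_n(2)-\tilde a_n(2)\|_{H^1}\ls_JN^{-1}.
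\]

The phase $\int_0^2\tilde r(\tau,x)\,d\tau$ vanishes for $x\le-1$. For $1\le x\le3$, it equals
\[
\frac1{2J}\sum_{n\in I}\frac1n\longrightarrow\frac{\log2}2.
\]
Take nonzero, nonnegative $f\in C_c^\infty((-3,-1))$ and $g\in C_c^\infty((1,3))$. One integration by parts shows that each fast component pairs with $f$ or $g$ to give $O_J(N^{-1})$. There are $O_J(N)$ such components, so
\[
\lim_{N\to\infty}\jp{(S(2/N)\ga_0^{J,N})f,g}=e^{-i(\log2)/2}\jp{f,u}\jp{u,g}.
\]
This limit is independent of $J$ and differs from $\jp{f,u}\jp{u,g}$. Now choose $N=N_J\to\infty$ sufficiently fast. By \eqref{eq:cloud}, the pairs $(2/N_J,\ga_0^{J,N_J})$ converge to $(0,\pr u)$, but their images do not converge to $\pr u$.

\smallskip\noindent\textbf{The case $(s,\alpha)=(-1/2,1)$.}
This is the known norm inflation for one equation \cite{Kis,Oh}; see also \cite[Appendix A]{HKV}. We recall a short argument. Choose a real Schwartz function $u_0$ with $\int u_0=0$ and $\int u_0^3\ne0$. Its $\dot H^{-1/2}$ norm is finite, and can be made arbitrarily small by multiplying by a constant.

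The solution of the cubic NLS satisfies $\partial_t\int u=-i\int|u|^2u$. Hence $\widehat u(t_0,0)\ne0$ for some $t_0>0$. For the rescaled solutions $u_\lambda(t,x)=\lambda u(\lambda^2t,\lambda x)$, we have
\[
\|u_\lambda(0)\|_{H^{-1/2}}\le\|u_0\|_{\dot H^{-1/2}},\qquad\|u_\lambda(t_0/\lambda^2)\|_{H^{-1/2}}^2\gtrsim\log\lambda\quad(\lambda\to\infty).
\]
Since $\|\pr v\|_{\CH^{s,1}}=\|v\|_{H^s}^2$, the solution map is discontinuous at $(0,0)$. \qed

\section{The renormalised density}\label{sec:density}

\begin{proof}[Proof of Theorem \ref{thm:density}]
We first prove convergence. Let $\ga_0^k\in\CF$ converge to $\ga_0$ in $\CH^{0,\alpha}$, and let $\rho^k$ and $U^k(t)$ be the corresponding densities and propagators. For each $t$, choose a limit propagator $U(t)$ for $(t,\ga_0)$. By Proposition \ref{prop:apriori}, it is an isomorphism of $H^1$.

Let $f$ be a Schwartz function and $\psi^k(t):=U^k(t)f$. If $t_k\to t$, then $T(\ga_0^k)$ and $T(\ga^k(t_k))$ converge in operator norm, by \eqref{eq:K3} and \eqref{eq:conv}. The identity \eqref{eq:PU} thus upgrades $L^2$ convergence of any subsequence of $\psi^k(t_k)$ to $H^1$ convergence. By Lemma \ref{lem:compact} and Proposition \ref{prop:unique},
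\begin{equation}\label{eq:H1}
\inf_{|c|=1}\|\psi^k(t_k)-cU(t)f\|_{H^1}\to0\qquad\text{whenever }t_k\to t.
\end{equation}

Given $(t_0,x_0)$, choose $f$ with $(U(t_0)f)(x_0)\ne0$. By \eqref{eq:H1}, there is a closed rectangle $I\times I'$ centred at $(t_0,x_0)$ on which $|\psi^k|$ is bounded below for all large $k$. The functions $w^k:=\partial_x\psi^k/\psi^k$ are unaffected by constant phases. Hence \eqref{eq:H1} implies that they converge in $C(I;L^2(I'))$. The Schr\"odinger equation for $\psi^k$ gives
\[
\partial_x\rho^k=i\partial_tw^k+\partial_x^2w^k+\partial_x\big((w^k)^2\big).
\]
Therefore $\partial_x\rho^k$ converges in distributions near every point, and so in $\mathcal D'(\R^2)$.

For $F\in C_c^\infty(\R^2)$, we can write $F-\omega\int F\,dx=\partial_xG$ with $G\in C_c^\infty(\R^2)$. Then
\[
\iint\overline\rho^{\,k}F\,dx\,dt=-\iint(\partial_x\rho^k)G\,dx\,dt
\]
converges. Interlacing two sequences of data shows that the limit depends only on $\ga_0$. Continuity follows by the approximation argument used after \eqref{eq:conv}.

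We now show that renormalisation is necessary for $\alpha>2$. With $\chi$ as above, let
\[
\psi_{j,n}(x):=\chi(x-2j)e^{inx},\qquad\ga_0^N:=\frac{\log N}N\sum_{j=-N}^0\sum_{n=1}^N\pr{\psi_{j,n}}.
\]
The double sum has bounded operator norm and rank $O(N^2)$. Hence $\|\ga_0^N\|_{\FS^\alpha}\ls N^{2/\alpha-1}\log N\to0$. By Lemma \ref{lem:Macaev} and conservation of the $\FS^\alpha$ norm, the corresponding solutions satisfy $\|T(t)\|\ls1$.

Let $U(t)$ be the propagator of one of these solutions. By \eqref{eq:PU}, the derivative $\partial_t(U^*xU)=2U^*PU$ differs from $2P$ by a uniformly bounded operator. For $0\le t\le1$, it follows that
\[
\|(x-2j-2nt)U(t)\psi_{j,n}\|\le\|(x-2j+2t(P-n))\psi_{j,n}\|+C\le C_1.
\]
Thus at least three quarters of the mass of $U(t)\psi_{j,n}$ lies within distance $2C_1$ of $2j+2nt$. For every $n$ and $t$, some $j\in\{-N,\dots,0\}$ satisfies $|2j+2nt|\le1$. Summing over $n$ gives
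\[
\int_{|x|\le2C_1+1}\rho_{S(t)\ga_0^N}(x)\,dx\ge\tfrac34\log N\qquad(0\le t\le1).
\]
These densities are nonnegative, so they do not converge in $\mathcal D'(\R^2)$.
\end{proof}

\end{document}
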